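\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Exponential convergence near the time-one map of an Anosov flow]
{A short proof of exponential convergence near the time-one map of a generic
conservative Anosov flow in dimension three}
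\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a diffeomorphism close to the time-one map of a generic
volume-preserving Anosov flow on a closed $3$-manifold. Tsujii and Zhang proved
that under iteration of $f$ all smooth probability measures converge
exponentially fast to one invariant measure. We give a short proof, which needs
closeness only in the $C^3$ topology. It rests on one inequality: the pairing
of a function that is regular along unstable leaves with a function that is
regular along stable leaves is bounded by negative Sobolev norms. This makes
correlations submultiplicative under doubling of time, so that mixing of the
unperturbed flow implies exponential convergence for all nearby maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Call a diffeomorphism \emph{stably transitive} when every sufficiently small
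perturbation of it has a dense orbit. Transitive Anosov diffeomorphisms are the
basic examples. Non-hyperbolic ones were found by Shub (see \cite{HPS}) and
Ma\~n\'e \cite{Man}, and Bonatti and D\'iaz \cite{BD} produced others by
perturbing time-one maps of transitive Anosov flows. This left the following
question.

\begin{question}
Can the time-one map of an Anosov flow itself be stably transitive?
\end{question}

Tsujii and Zhang \cite{TZ} showed that it can, in the $C^{\mathbf s}$ topology
with $\mathbf s$ large. They obtained this from a much stronger statistical
theorem, proved by a long microlocal argument. The purpose of this paper is to
prove that theorem by a short and elementary one.

\subsection{Main result}

Let $M$ be a closed connected Riemannian $3$-manifold with normalized volume
$\Leb$, and let $\fU(M)$ be the space of $C^\infty$ Anosov flows
$g=(g^t)_{t\in\R}$ that preserve $\Leb$.

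\begin{thm}\label{thm:main}
There is a $C^3$-open and $C^\infty$-dense set $\fU_0\subset\fU(M)$ with the
following property. For each $g\in\fU_0$ there are $C_g,\kappa_g>0$ and a
neighborhood $\fV$ of $g^1$ in $\Diff^3(M)$ such that every $f\in\fV$ has an
invariant probability measure $\nu_f$ satisfying
\[
\Big|\int u\cdot v\circ f^n\,d\Leb-\int u\,d\Leb\int v\,d\nu_f\Big|
\le C_g\,e^{-\kappa_g n}\|u\|_{C^1}\|v\|_{C^1}
\]
for all $u,v\in C^1(M)$ and $n\ge0$.
\end{thm}

This is \cite[Theorem 1.3]{TZ}, with the two unspecified orders of
differentiability there taken to be $\mathbf s=3$ and $r=1$, and with a
constant independent of $f$. The map $f$ need not preserve volume. The set
$\fU_0$ is defined by the non-vanishing of one second derivative at one
periodic orbit (Appendix \ref{app}). As in \cite{TZ}, it contains no contact
flow.

\subsection{Stable transitivity}

For completeness we recall from \cite{TZ} how the theorem answers the question.

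\begin{cor}
If $g\in\fU_0$ and $f$ is sufficiently $C^3$-close to $g^1$, then $\nu_f$ has
full support and $f$ is topologically mixing.
\end{cor}

\begin{proof}
We may assume $|\det Df|\le e^{\kappa_g/2}$. Let $u,v\ge0$ be non-zero $C^1$
functions. The integral $\int v\circ f^n\,d\Leb$ is at least
$e^{-\kappa_gn/2}\int v\,d\Leb$, and it equals
$\int v\,d\nu_f+O(e^{-\kappa_gn})$. Hence $\int v\,d\nu_f>0$, and then
$\int u\cdot v\circ f^n\,d\Leb>0$ for all large $n$.
\end{proof}

\subsection{Earlier approaches and difficulties}

Since the work of Chernov \cite{Che}, Dolgopyat \cite{Dol} and Liverani
\cite{Liv}, rates of mixing for Anosov flows have been derived from the joint
non-integrability of the stable and unstable foliations. In dimension three,
Tsujii \cite{Tsu} found that the twisting of $E^s$ along a short unstable arc
is, up to an affine term, a rescaled copy of a function from a compact family,
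which he called a \emph{template}. He proved that for generic flows the
templates satisfy an oscillatory integral bound, called (NI), and deduced
exponential mixing. Templates were developed further in \cite{TZ23}.

A perturbation $f$ of $g^1$ has a center foliation that is in general not
smooth, and $f$ does not act on its leaves by translations. So there is no
invariant decomposition into center frequencies. The proof in \cite{TZ} deals
with this by constructing normal forms, scales and charts that depend on the
point and the frequency, a wave-packet transform, and an anisotropic Hilbert
space on which the transfer operator is quasi-compact. The cancellation comes
either from (NI) or from the affine term (the torsion), according to the size
of the latter.

\subsection{Outline of the proof}

Let $X$ and $Y$ be unit vector fields spanning the unstable and stable bundles
of $f$, and let $\cL$ be the transfer operator. We prove that for some
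$\beta>0$, uniformly in $f$,
\begin{equation}\label{eq:intro}
\Big|\int uv\,d\Leb\Big|\le C\big(\|u\|_{H^{-\beta}}+\|Xu\|_{H^{-\beta}}\big)
\big(\|v\|_{H^{-\beta}}+\|Yv\|_{H^{-\beta}}\big).
\end{equation}
A correlation at time $2n$ is the pairing of $\cL^nu$, which is regular along
$X$, with $v\circ f^n$, which is almost constant along $Y$. The
$H^{-\beta}$-norms of these two functions are themselves correlations at time
$n$. So \eqref{eq:intro} gives $c_{2n}\le C(c_n+e^{-\kappa n})^2$ for the
largest correlation $c_n$ at time $n$. Exponential decay follows once $c_n$ is
small on a suitable finite range of times. This holds for $g^1$ because $g$ is
mixing, and it is an open condition.

To prove \eqref{eq:intro} we mollify at a scale $\delta$ and cut the manifold
into small boxes, on which $X$ and $Y$ may essentially be replaced by
$\partial_x+B(y)\partial_z$ and $\partial_y+A(x)\partial_z$. A Fourier
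transform in $z$ leaves an integral operator on an interval, with kernel
$e^{i\eta(yA(x)-xB(y))}$. Its norm gains a power of $\delta$ because the graph
of $A$ contains few approximate parallelograms. This in turn follows by
compactness from the fact that no template is affine.

Three features keep the argument short. The inequality \eqref{eq:intro} does
not involve iteration, so center frequencies never have to be followed along
orbits. The operator bound holds for every $B$ and is insensitive to the affine
part of $A$, so torsion plays no role. Finally, only a qualitative property of
templates is used, so neither (NI) nor the theorem that it is generic is needed.

Several ideas are borrowed. Lemma \ref{lem:template} is a crude form of
Tsujii's self-similarity of templates \cite{Tsu}. The periodic obstruction that
defines $\fU_0$ is that of Foulon and Hasselblatt \cite{FH}; see \cite{LXZ} for
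a version for diffeomorphisms. Leclerc \cite{Lec} has derived non-concentration
estimates from templates. The use of additive energy to bound oscillatory
integrals follows Dyatlov and Zahl \cite{DZ}, and Khalil \cite{Kha} has used
non-concentration near affine subspaces to prove exponential mixing. Playing
stable averages against unstable ones is the mechanism of \cite{Liv}, and of
the recent work of Dong and Qiao \cite{DQ} on time changes of homogeneous
flows. One may view \eqref{eq:intro} as a quantitative Hopf argument (compare
\cite{CHT}), similar in form to the div--curl lemma \cite{Mur}. To our
knowledge, the inequality \eqref{eq:intro} and its use for doubling the time
are new.

\subsection{Plan of the paper}

Section \ref{sec:basic} fixes the setting, and Section \ref{sec:template}
bounds the model operator. In Section \ref{sec:bilinear} we state
\eqref{eq:intro} as Theorem \ref{thm:bilinear} and deduce Theorem
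\ref{thm:main}. Section \ref{sec:scales} reduces Theorem \ref{thm:bilinear} to
an estimate at one scale, which is proved in Section \ref{sec:onescale}.
Appendix \ref{app} treats genericity.

No result of \cite{Tsu,TZ23,TZ} is used. From dynamics we quote only the
classical facts (F1)--(F4) of Section \ref{sec:basic}, textbook properties of
Anosov flows, and, in the appendix, Anosov's alternative and Journ\'e's lemma.

\subsection*{Notation}

Functions on $M$ are real, $\langle u,v\rangle=\int uv\,d\Leb$, and $\|\cdot\|$
is the $L^2$-norm. The norm of the Sobolev space $H^t$ is
$\|u\|_t=\|(1-\Delta)^{t/2}u\|$. Multiplication by a $C^\tau$ function is
bounded on $H^t$ when $|t|<\tau<1$. We put $J=|\det Df|$ and
$\cL u=(u/J)\circ f^{-1}$, so that
$\langle\cL u,v\rangle=\langle u,v\circ f\rangle$.

The letter $\fV$ denotes a neighborhood of $g^1$ in $\Diff^3(M)$, which will be
shrunk finitely many times. The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and
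the word ``bounded'' refer to constants that are uniform over $f\in\fV$.

\section{Basic properties and standing assumptions}\label{sec:basic}

\begin{defi}
A flow $g\in\fU(M)$ is \emph{rough} if it has a periodic point $p$ such that
the restriction of the plane field $E^u\oplus E^s$ to the strong unstable leaf
$W^u(p)$ is not differentiable at $p$.
\end{defi}

\begin{prop}\label{prop:generic}
The rough flows contain a $C^3$-open and $C^\infty$-dense subset $\fU_0$ of
$\fU(M)$. Every rough flow is mixing with respect to $\Leb$.
\end{prop}

The proof is in Appendix \ref{app}. From now on $g$ is a fixed rough flow, and
we prove the conclusion of Theorem \ref{thm:main} for it. We may assume that
its bundles $E^u$ and $E^s$ are oriented. Indeed, this holds on a connected
finite cover, the lifted flow is rough, maps near $g^1$ lift to maps near the
lifted time-one map, and the conclusion descends to $M$.

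Choose a continuous metric with volume $\Leb$ for which the invariant splitting
of $g$ is orthogonal, the generator has length one, and
$\mu:=\|Dg^1|_{E^u}\|>1$ everywhere. Then $Dg^1$ is diagonal with entries
$\mu,1,\mu^{-1}$. We give $M$ a smooth metric with volume $\Leb$ that is
sufficiently close to this one.

For small $\fV$, every $f\in\fV$ is partially hyperbolic, with an oriented
splitting $E^u\oplus E^c\oplus E^s$ whose orientations it preserves. Let
$X\in E^u$ and $Y\in E^s$ be the positive unit vector fields. Let
$\imath^u_p,\imath^s_p:\R\to M$ be the positive arclength parametrizations of
the unstable and stable leaves, starting at $p$. The Gram--Schmidt process
applied to $(E^u,E^c,E^s)$ gives an orthonormal frame $(e_1,e_2,e_3)$ with
$e_1=X$. In this frame $Df$ is upper triangular, with diagonal entries
$\mu_1,\mu_2,\mu_3$ close to $\mu,1,\mu^{-1}$. Thus, for some $\lambda>0$,
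\begin{equation}\label{eq:rates}
\mu_1\ge e^{\lambda},\qquad |Df\,Y|\le e^{-\lambda},\qquad
m:=\mu_3/\mu_2\ge\mu_1^{-9/8}.
\end{equation}

We use four classical facts.

\smallskip\noindent
\textbf{(F1)} \emph{The splitting depends continuously on $(f,p)$, and
$\imath^u_p(t)$ depends continuously on $(f,p,t)$} \cite{HPS}.

\smallskip\noindent
\textbf{(F2)} \emph{The fields $X$ and $Y$ are bounded in $C^\theta$, where
$\theta=9/10$.}

This is the pointwise H\"older section theorem \cite{PSW}. To check the
exponent and the uniformity, let $D(p,q)$ be the angle between $E^s(p)$ and
$E^s(q)$, compared by parallel transport. By our choice of the metric and of
$\fV$, nearby points satisfy
\[
D(p,q)\le(1+\eps)\mu(p)^{-1}D(fp,fq)+O(d(p,q)),\qquad
d(fp,fq)\le(1+\eps)\mu(p)\,d(p,q),
\]
with $\eps$ so small that $k:=\sup(1+\eps)^2\mu^{\theta-1}<1$. For $t>0$ the
finite number $H_t=\sup D/(d+t)^\theta$ then satisfies $H_t\le kH_t+O(1)$. Let
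$t\to0$. For $E^u$ use $f^{-1}$.

\smallskip\noindent
\textbf{(F3)} \emph{The frame $(e_1,e_2,e_3)$ is $C^2$ along unstable leaves,
and $Y$ is $C^2$ along stable leaves, with bounded derivatives.}

This is the strong unstable manifold theorem \cite[\S5]{HPS} for the $C^2$ map
that $Df$ induces on the flag bundle of $M$. That map contracts the fibers near
the invariant section $E^u\subset E^u\oplus E^c$, so its strong unstable
manifolds through the section are the graphs of the section over the unstable
leaves of $f$. The graph transform bounds their $C^2$-size in terms of the
hyperbolicity constants and the $C^3$-size of $f$. For $Y$ use $f^{-1}$.

\smallskip\noindent
\textbf{(F4)} \emph{Put $\phi=\log(J/|Df\,Y|)$. In a foliation box, the
conditional measures of $\Leb$ on stable plaques have densities $\varrho$ with
respect to arclength, and for $p,q$ on one plaque}
\[
\varrho(q)/\varrho(p)=\exp\sum_{k\ge0}\big(\phi(f^kp)-\phi(f^kq)\big).
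\]
\emph{The same holds for unstable plaques, with $f^{-1}$ in place of $f$.}

This is absolute continuity \cite{BP,PS} combined with Fubini's theorem. When
transversals carry the flux measure of $Y$, the Jacobian of $f$ between them is
$e^\phi$, and the right side is the usual product formula for the Jacobian of
the stable holonomy.

\begin{lemma}\label{lem:holder}
\begin{enumerate}
\item Let $Z\in\{X,Y\}$. If a function $\phi$ is bounded in $C^\theta$ and
$Z^2\phi$ is bounded, then $Z\phi$ is bounded in $C^{1/4}$.
\item There is $\tau\in(0,1/4)$ such that the distributional divergences
$\dv X$, $\dv Y$ and the functions $X\log\cL^n1$, $n\ge0$, are bounded in
$C^\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\imath_p$ be the integral curve of $Z$ from $p$. Taylor's formula
gives
\[
Z\phi(p)=t^{-1}\big(\phi(\imath_p(t))-\phi(p)\big)+O(t).
\]
In particular $Z\phi$ is bounded. For nearby $p,q$ take $t=d(p,q)^{1/2}$. In a
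chart $\imath_p(t)=p+tZ(p)+O(t^2)$, so
$d(\imath_p(t),\imath_q(t))\lesssim t^2$. Hence
$|Z\phi(p)-Z\phi(q)|\lesssim t^{2\theta-1}+t\lesssim d(p,q)^{1/4}$.

(2) Integration by parts on each plaque in (F4) gives
\[
\dv Y=Y\log\varrho=-\sum_{k\ge0}Y(\phi\circ f^k),\qquad
Y(\phi\circ f^k)=|Df^kY|\cdot(Y\phi)\circ f^k .
\]
The $k$-th term is $O(e^{-\lambda k})$. By (1), (F2) and (F3), its
$C^{1/4}$-norm is at most $C^{k+1}$. By interpolation its $C^\tau$-norm is
$O(e^{-\lambda k/2})$ for small $\tau$. The same argument with $f^{-1}$ applies
to $\dv X$ and to $X\log\cL^n1=-\sum_{k=1}^nX(\log J\circ f^{-k})$.
\end{proof}

\section{Templates, non-concentration and a model operator}\label{sec:template}

\subsection{The slope function and its templates}

Write
\begin{equation}\label{eq:slope}
Y=\varkappa\,(e_3+a\,e_2+b\,e_1),\qquad\varkappa\asymp1 .
\end{equation}
The \emph{slope function} $a$ describes the plane $E^u\oplus E^s$, which is
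spanned by $e_1$ and $e_3+ae_2$. We put $a_p=a\circ\imath^u_p$. The invariance
of $E^s$ gives
\begin{equation}\label{eq:rec}
a=\psi+m\cdot a\circ f,
\end{equation}
where $-\mu_2\psi$ is the $(2,3)$ entry of $Df$. By (F3), the functions $\psi$,
$\log m$ and $\log\mu_1$ are bounded in $C^2$ along unstable leaves.

\begin{lemma}\label{lem:template}
Let $f\in\fV$, $p\in M$ and $0<\ell\le1$. Let $n\ge0$ be the least integer such
that $f^n\imath^u_p([-2\ell,2\ell])$ has length at least $1$. Then on $[-2,2]$
\[
a_p(\ell t)=L(t)+w\,T(t),\qquad T=R+S\cdot a_{f^np}\circ r .
\]
Here $L$ is affine, $w\gtrsim\ell^{9/8}$ is a number, the functions $R,S,r$ are
bounded in $C^2$, $r(0)=0$, and $S,r'\gtrsim1$.
\end{lemma}

We call such a function $T$ a \emph{template} of $f$.

\begin{proof}
For $0\le k\le n$ write
$\gamma_k(t)=f^k\imath^u_p(\ell t)=\imath^u_{f^kp}(r_k(t))$, and let $\ell_k$
be the length of $\gamma_k$. Then $\ell_n\asymp1$ and
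$\ell_{k+1}\ge e^\lambda\ell_k$. For $\phi\in\{\mu_1,m\}$ put
$\phi^{(k)}=\prod_{i<k}\phi\circ\gamma_i$. Since $\sum_i\ell_i\lesssim1$, we
have $\phi^{(k)}(t)\asymp\phi^{(k)}(0)$. In particular
$r_k'=\ell\mu_1^{(k)}\asymp\ell_k$. Summing geometric series, we obtain in turn
\[
|(\log\phi^{(k)})'|\lesssim\ell_k,\qquad|r_k''|\lesssim\ell_k^2,\qquad
|(\log\phi^{(k)})''|\lesssim\ell_k^2 .
\]
Let $w=m^{(n)}(0)$. The last inequality of \eqref{eq:rates}, used from time $k$
to time $n$, gives $m^{(k)}\lesssim w\,\ell_k^{-9/8}$. For $k=0$ this says
$w\gtrsim\ell^{9/8}$. Iterating \eqref{eq:rec},
\[
a_p(\ell t)=\sum_{k<n}m^{(k)}(t)\,\psi(\gamma_k(t))
+m^{(n)}(t)\,a_{f^np}(r_n(t)).
\]
The sum over $k$ has second derivative
$\lesssim\sum_km^{(k)}\ell_k^2\lesssim w\sum_k\ell_k^{7/8}\lesssim w$. Write it
as $L+wR$, where $L$ is its first-order Taylor polynomial at $0$, and take
$S=m^{(n)}/w$ and $r=r_n$.
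\end{proof}

\begin{lemma}\label{lem:limit}
Let $f_j\to g^1$ in $\fV$, and let $T_j$ be a template of $f_j$. Then a
subsequence of $(T_j)$ converges uniformly to a function that is not affine on
any interval.
\end{lemma}

\begin{proof}
In this proof $a$ is the slope function of $g^1$. By (F1) and the
Arzel\`a--Ascoli theorem, a subsequence converges uniformly to
$T=R+S\cdot a_q\circ r$. Here $q$ is the limit of the points $f^np$ of Lemma
\ref{lem:template}, the functions $R,S,r$ are $C^{1,1}$, $r(0)=0$, and
$S,r'>0$. If $T$ is affine on an interval $I$, then $a_q$ is $C^{1,1}$ on
$r(I)$. So it suffices to show that $a$ is not $C^{1,1}$ on any unstable arc.

Suppose it is. Let $\mathcal O$ be the closed orbit in the definition of
roughness. Since $g$ is transitive, the weak stable manifold of $\mathcal O$ is
dense, so it contains an interior point $p$ of the arc. Apply Lemma
\ref{lem:template} to $g^1$ at $p$ and let $\ell\to0$. The resulting templates
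have second derivative $O(\ell^2/w)=O(\ell^{7/8})$. Hence a limit
$T=R+S\cdot a_q\circ r$ as above is affine on $[-2,2]$, and $q\in\mathcal O$
because $n\to\infty$. Thus $a_q$ is differentiable at $0$. So $E^u\oplus E^s$
is differentiable along $W^u(q)$ at $q$. By flow invariance the same holds at
every point of $\mathcal O$, which contradicts roughness.
\end{proof}

\subsection{Non-concentration}

For $x=(x_1,x_2,x_3)\in\R^3$ put
\[
F_p(x)=a_p(x_1)+a_p(x_2)-a_p(x_3)-a_p(x_1+x_2-x_3).
\]

\begin{prop}\label{prop:nc}
For small $\fV$ there is $\sigma\in(0,1/8)$ such that for all $f\in\fV$,
$p\in M$, $\eps>0$ and every cube $Q=x^0+[0,\ell]^3$ with $0<\ell\le1$,
\[
\big|\{x\in Q:|F_p(x)|\le\eps\ell^{9/8}\}\big|\lesssim\eps^{8\sigma}\ell^3 .
\]
\end{prop}

\begin{proof}
We claim that for small $\fV$ there is an integer $K\ge2$ with the following
property: whenever such a cube is divided into $K^3$ equal cubes, the
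inequality $|F_p|>K^{-1}\ell^{9/8}$ holds throughout one of them.

Otherwise there are maps $f_j\to g^1$, points $p_j$ and cubes
$x^j+[0,\ell_j]^3$ for which this fails with $K=j$. For $t\in[0,1]^3$ put
$t_4=t_1+t_2-t_3$. Four applications of Lemma \ref{lem:template} give
\[
F_{p_j}(x^j+\ell_jt)=L_j(t)+\sum_{i=1}^4\pm w_{i,j}T_{i,j}(t_i),
\]
with $L_j$ affine and $T_{i,j}$ templates of $f_j$. Divide by
$\|L_j\|_{C^0}+\sum_iw_{i,j}$, which is $\gtrsim\ell_j^{9/8}$. By Lemma
\ref{lem:limit}, a subsequence of the quotients converges uniformly to
\[
G(t)=L(t)+\sum_{i=1}^4\pm w_iT_i(t_i),\qquad\|L\|_{C^0}+\sum_iw_i=1,
\]
where no $T_i$ is affine on any interval. The $j$-th quotient is $O(1/j)$ at
some point of each of the $j^3$ small cubes, so $G\equiv0$. In the sense of
distributions $0=\partial_1\partial_2G=-w_4T_4''(t_4)$, so $w_4=0$. Then
$\partial_i^2G=0$ gives $w_i=0$ for $i\le3$, and finally $L=0$. This
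contradicts the normalization and proves the claim.

Now discard the small cube given by the claim, and repeat inside each of the
others. After $n$ steps the remaining cubes have volume $(1-K^{-3})^n\ell^3$,
and $|F_p|>K^{-2n}\ell^{9/8}$ outside them. The proposition follows.
\end{proof}

\subsection{The model operator}

\begin{prop}\label{prop:model}
Let $f\in\fV$ and $p\in M$, and let $I$ be an interval of length $\ell\le1$.
Let $A$ be the sum of $a_p$ and any affine function, let $B:I\to\R$ be any
measurable function, and let $\eta\ne0$. Then the operator
\[
\cT\varphi(y)=\int_Ie^{i\eta(yA(x)-xB(y))}\varphi(x)\,dx
\]
on $L^2(I)$ satisfies $\|\cT\|\lesssim\ell\,(|\eta|\ell^{17/8})^{-\sigma}$.
\end{prop}

\begin{proof}
Put $E(t)=\sup_{c\in\R}\big|\ell^{-1}\int_Ie^{i(tA(x)+cx)}dx\big|$ and
$N=|\eta|\ell$, and let $\Av$ be the average over $t\in[-N,N]$. The kernel of
$\cT\cT^*$ is at most $\ell E(\eta(y-y'))$ in modulus. Bounding $\|\cT\cT^*\|$
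by the Hilbert--Schmidt norm, we get
\[
\|\cT\|^4\le2\ell^4\Av E^2\le2\ell^4(\Av E^4)^{1/2}.
\]
Let $G=1_Ie^{itA}$ and $\Pi=\{x\in I^3:x_1+x_2-x_3\in I\}$. Since
$\widehat G^2=\widehat{G*G}$ and $G*G$ is supported in an interval of length
$2\ell$,
\[
\ell^4E(t)^4\le\|G*G\|_{L^1}^2\le2\ell\,\|G*G\|_{L^2}^2
=2\ell\int_\Pi e^{itF_p(x)}\,dx .
\]
The affine part of $A$ has cancelled in the last integral. Now
$|\Av e^{itF_p}|\le\min\{1,(N|F_p|)^{-1}\}$. By Proposition \ref{prop:nc} and
$8\sigma<1$,
\[
\Av E^4\le2\ell^{-3}\int_0^1\big|\{x\in I^3:|F_p(x)|\le(Ns)^{-1}\}\big|\,ds
\lesssim(N\ell^{9/8})^{-8\sigma}.\qedhere
\]
\end{proof}

\section{The bilinear estimate and exponential convergence}\label{sec:bilinear}

Our central estimate is the following. It is proved in Sections
\ref{sec:scales} and \ref{sec:onescale}.

\begin{thm}[Bilinear estimate]\label{thm:bilinear}
For small $\fV$ there is $\beta\in(0,\tau)$ such that for all $f\in\fV$ and
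$u,v\in C^1(M)$,
\[
|\langle u,v\rangle|\lesssim\big(\|u\|_{-\beta}+\|Xu\|_{-\beta}\big)
\big(\|v\|_{-\beta}+\|Yv\|_{-\beta}\big).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\kappa=\beta\lambda/8$ and $\epsilon_f=\|\log J\|_{C^0}$, and shrink $\fV$
so that $\epsilon_f\le\kappa$. The operators $\cL^n$ and $v\mapsto v\circ f^n$
have norm at most $e^{\epsilon_fn/2}$ on $L^2$. Define
\[
c_n=\sup\big\{|\langle u,v\circ f^n\rangle|:\ \|u\|_\beta\le1,\
\|v\|_\beta\le1,\ \langle u,1\rangle=0\big\}.
\]
Let $c_n^\Lambda$ be the same supremum with $u,v$ restricted to the
finite-dimensional space $\mathcal E_\Lambda$ spanned by the eigenfunctions of
$(1-\Delta)^{1/2}$ with eigenvalue at most $\Lambda$. Orthogonal projection to
$\mathcal E_\Lambda$ moves a point of the unit ball of $H^\beta$ by at most
$\Lambda^{-\beta}$ in $L^2$, so
\begin{equation}\label{eq:trunc}
c_n\le c_n^\Lambda+2e^{\epsilon_fn/2}\Lambda^{-\beta}.
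\end{equation}

\smallskip\noindent\emph{Step 1: doubling the time.}
Let $n'\in\{n,n+1\}$ and $\Lambda=e^{\lambda n/2}$. Take $u,v$ as in the
definition of $c^\Lambda_{n+n'}$, so that
$\|\nabla u\|,\|\nabla v\|\le\Lambda$. We have
$\langle u,v\circ f^{n+n'}\rangle=\langle U,V\rangle$, where
\[
U=\cL^nu,\qquad V=v\circ f^{n'}-\langle v\circ f^{n'},1\rangle .
\]
By duality, $\|U\|_{-\beta}\le c_n$ and $\|V\|_{-\beta}\le c_{n'}$. Since
$U=\cL^n1\cdot u\circ f^{-n}$, the chain rule gives
\[
XU=(X\log\cL^n1)\,U+|Df^{-n}X|\,\cL^n(Xu),\qquad
YV=|Df^{n'}Y|\,(Yv)\circ f^{n'} .
\]
The first term of $XU$ is $O(c_n)$ in $H^{-\beta}$, by Lemma
\ref{lem:holder}(2). The second term of $XU$, and also $YV$, has $L^2$-norm
$\lesssim e^{-\lambda n}e^{\epsilon_fn/2}\Lambda\le e^{-\kappa n}$. The error
term in \eqref{eq:trunc} at time $n+n'$ is $O(e^{-2\kappa n})$. Theorem
\ref{thm:bilinear} therefore yields a constant $C_0$, independent of $n$ and
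$f$, such that
\[
c_{n+n'}\le C_0(c_n+e^{-\kappa n})(c_{n'}+e^{-\kappa n'}).
\]
With $d_n=(C_0+1)(c_n+e^{-\kappa n})$ this gives
\begin{equation}\label{eq:double}
d_{n+n'}\le d_n\,d_{n'}\qquad(n'=n,\ n+1).
\end{equation}

\smallskip\noindent\emph{Step 2: a finite range of times.}
Now fix $\Lambda$ with $4(C_0+1)\Lambda^{-\beta}<1/6$. The flow $g$ is mixing
and $\mathcal E_\Lambda$ is finite-dimensional, so $c_n^\Lambda\to0$ when
$f=g^1$. Choose $N\ge1$ such that, for $f=g^1$,
\[
(C_0+1)(c_n^\Lambda+e^{-\kappa n})<1/6\qquad(N\le n\le2N).
\]
Each $c_n^\Lambda$ is continuous in $f$. We shrink $\fV$ so that these finitely
many inequalities, and also $e^{\epsilon_fN}\le2$, hold for all $f\in\fV$. By
\eqref{eq:trunc}, $d_n\le1/3\le3^{-n/(2N)}$ for $N\le n\le2N$. For $n>2N$ we
write $n=\lfloor n/2\rfloor+\lceil n/2\rceil$ and use \eqref{eq:double}. By
induction $d_n\le3^{-n/(2N)}$ for all $n\ge N$. Also $c_n\le2$ for $n<N$. Hence
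\[
c_n\lesssim e^{-\kappa_gn}\quad(n\ge0),\qquad\kappa_g=\frac{\log3}{2N}.
\]

\smallskip\noindent\emph{Step 3: the limit measure}
(compare \cite[Proposition 4.1]{BORH}).
The function $\cL1-1$ has mean zero and is bounded in $C^1$. So for
$v\in C^1(M)$,
\[
|\langle1,v\circ f^{n+1}\rangle-\langle1,v\circ f^n\rangle|
=|\langle\cL1-1,v\circ f^n\rangle|\lesssim e^{-\kappa_gn}\|v\|_{C^1}.
\]
Thus $f^n_*\Leb$ converges weakly to an invariant probability measure $\nu_f$,
and $|\langle1,v\circ f^n\rangle-\int v\,d\nu_f|\lesssim
e^{-\kappa_gn}\|v\|_{C^1}$. This is the theorem for constant $u$. For $u$ of
mean zero it is the bound on $c_n$, and the general case follows by linearity.
\end{proof}

\section{Proof of Theorem \ref{thm:bilinear}}\label{sec:scales}

Cover $M$ by finitely many charts in which $\Leb$ is Lebesgue measure, and take
smooth functions $\chi_j$ supported in them with $\sum_j\chi_j^2=1$. Then
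$\langle u,v\rangle=\sum_j\langle\chi_ju,\chi_jv\rangle$. For $Z\in\{X,Y\}$ put
\[
N_Z(u)=\|u\|_{-\beta}+\|Zu\|_{-\beta}.
\]
Since $Z\chi_j$ is bounded in $C^\theta$, we have
$N_Z(\chi_ju)\lesssim N_Z(u)$. So we may work in one chart, with $u$ and $v$
supported in the support of $\chi_j$. Fix a compact neighborhood
$\Omega\subset\R^3$ of that support inside the chart.

To a small $\delta>0$ we associate the scale $\rho=\delta^{4/9}$ and the norms
\[
[u]_Z=\|u\|+\delta\|\nabla u\|+\rho\|Zu\| .
\]
The next proposition is proved in Section \ref{sec:onescale}.

\begin{prop}[Estimate at one scale]\label{prop:onescale}
There are $\gamma,\delta_0>0$ such that for $f\in\fV$, $0<\delta\le\delta_0$
and smooth $u,v$ supported in $\Omega$,
\[
\delta\,|\langle\partial_iu,v\rangle|\lesssim\delta^\gamma\,[u]_X[v]_Y
\qquad(i=1,2,3).
\]
\end{prop}

Fix $0<\beta<\min\{\tau,\gamma/2,1/10\}$. For a smooth function $k$ supported
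in the unit ball write $k_\delta=\delta^{-3}k(\cdot/\delta)$. We take
$\delta_0<1$ so small that $k_\delta*u$ and $k_\delta*v$ are supported in
$\Omega$. We claim that
\begin{equation}\label{eq:moll}
[k_\delta*u]_Z\lesssim\delta^{-\beta}N_Z(u),
\end{equation}
with a constant depending on $k$.

Convolution with $k_\delta$ or with $\delta\nabla k_\delta$ maps $H^{-t}$ to
$L^2$ with norm $O(\delta^{-t})$ for $t\ge0$. This bounds the first two terms
of $[k_\delta*u]_Z$. For the third we use the commutator familiar from
\cite{DL}. Cut $Z$ off outside a neighborhood of $\Omega$ and write
\[
Z(k_\delta*u)=k_\delta*(Zu+u\dv Z)+\mathcal Cu,\qquad
\mathcal Cu=\sum_i\big(Z_i\,(\partial_ik_\delta*u)-\partial_ik_\delta*(Z_iu)\big).
\]
The first term is $O(\delta^{-\beta}N_Z(u))$ in $L^2$, by Lemma
\ref{lem:holder}(2). The operator $\mathcal C$ has kernel
$\nabla k_\delta(p-q)\cdot(Z(p)-Z(q))$, so its norm on $L^2$ is
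$O(\delta^{\theta-1})$. Multiplication by $Z_i$ is bounded on $H^{-1/2}$, so
$\mathcal C$ maps $H^{-1/2}$ to $L^2$ with norm $O(\delta^{-3/2})$. By
interpolation,
\[
\|\mathcal Cu\|\lesssim\delta^{-1/10-3\beta}\|u\|_{-\beta}
\le\rho^{-1}\|u\|_{-\beta}.
\]
This proves \eqref{eq:moll}.

Now fix $k$ with $\int k=1$, and put $k^i(x)=x_ik(x)$. Then
$\partial_\delta k_\delta=-\sum_i\partial_i(k^i_\delta)$. Hence
$\Phi(\delta)=\langle k_\delta*u,k_\delta*v\rangle$ satisfies
\[
\Phi'(\delta)=\sum_i\Big(\langle\partial_i(k_\delta*u),k^i_\delta*v\rangle
-\langle\partial_i(k^i_\delta*u),k_\delta*v\rangle\Big).
\]
By Proposition \ref{prop:onescale} and \eqref{eq:moll},
$|\Phi'(\delta)|\lesssim\delta^{\gamma-2\beta-1}N_X(u)N_Y(v)$, which is
integrable on $(0,\delta_0)$. Finally
$|\Phi(\delta_0)|\lesssim\|u\|_{-\beta}\|v\|_{-\beta}$, and
$\Phi(\delta)\to\langle u,v\rangle$ as $\delta\to0$. This proves Theorem
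\ref{thm:bilinear}.\qed

\section{Proof of Proposition \ref{prop:onescale}}\label{sec:onescale}

Recall that $\theta=9/10$. We use the three scales
\[
\delta=\rho^{9/4}\ \ll\ h=\rho^{3/2}\ \ll\ \rho .
\]

\subsection{Step I: Localization to thin boxes}

For $p\in\Omega$ take affine coordinates $(x,y,z)$ centered at $p$ with
\[
\partial_x=X(p),\qquad\partial_y=Y(p),\qquad\partial_z=\varkappa(p)e_2(p).
\]
The linear part of this change of coordinates and its inverse are bounded. A
\emph{box at $p$} is a set $\{|x|,|y|\le C\rho,\ |z|\le Ch\}$ with $C=O(1)$. On
a box, by (F2),
\begin{equation}\label{eq:near}
X=\partial_x+O(\rho^\theta),\qquad Y=\partial_y+O(\rho^\theta).
\end{equation}

We first reduce to the case where $u$ and $v$ are supported in one box. Take
$\omega\in C_c^\infty(\R)$ with $\sum_{j\in\Z}\omega(t-j)^2=1$. For each
$o\in\rho\Z^3$ near $\Omega$, let $\zeta_o$ be a unit linear form that vanishes
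on $X(o)$ and $Y(o)$. Consider the functions
\[
\chi(q)=\omega\big(\zeta_o(q)/h-j\big)\prod_{i=1}^3\omega\big((q_i-o_i)/\rho\big),
\qquad j\in\Z,
\]
whose supports meet $\Omega$. Their squares add up to $1$ on $\Omega$, and
their supports have bounded overlap. Since $\rho^{1+\theta}\le h$, each support
lies in a box at any of its points in $\Omega$. Moreover
$|\nabla\chi|\lesssim h^{-1}$ and
$|X\chi|,|Y\chi|\lesssim\rho^{-1}+\rho^\theta h^{-1}\lesssim\rho^{-1}$.
Therefore
\[
\sum_\chi[\chi u]_X^2\lesssim[u]_X^2,\qquad
\sum_\chi[\chi v]_Y^2\lesssim[v]_Y^2,\qquad
\langle\partial_iu,v\rangle=\sum_\chi\langle\partial_i(\chi u),\chi v\rangle,
\]
where the identity uses $\sum\chi\,\partial_i\chi=0$. The reduction follows
from the Cauchy--Schwarz inequality.

So let $u,v$ be supported in a box at $p$, with $[u]_X=[v]_Y=1$. By
\eqref{eq:near},
\begin{equation}\label{eq:dxdy}
\|\partial_xu\|+\|\partial_yv\|\lesssim\rho^{-1}+\rho^\theta\delta^{-1}
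\lesssim\rho^\theta\delta^{-1}.
\end{equation}
Hence $\delta\langle\partial_xu,v\rangle$ and
$\delta\langle\partial_yu,v\rangle=-\delta\langle u,\partial_yv\rangle$ are
$O(\rho^\theta)$. It remains to prove
\begin{equation}\label{eq:goal}
\delta\,|\langle\partial_zu,v\rangle|\lesssim\rho^{\sigma/16},
\end{equation}
which gives the proposition with $\gamma=\sigma/36$.

\subsection{Step II: The vector fields in a box}

\begin{lemma}\label{lem:box}
There are constants $c_1,c_2$, a continuous function $B$, and a function $A$
differing from $a_p$ by an affine function, such that on a box at $p$
\[
dz(X)=B(y)+c_1x+O(\rho^{5/4}),\qquad dz(Y)=A(x)+c_2y+O(\rho^{5/4}).
\]
\end{lemma}

\begin{proof}
Let $q=(x,y,z)$ lie in the box, and put $\phi=dz(Y)$. By (F2), (F3) and Lemma
\ref{lem:holder}(1), $Y\phi$ is bounded in $C^{1/4}$. Integrating it along the
stable leaf of $q$, we get
\[
\phi(q)=\phi(\imath^s_q(-y))+c_2y+O(\rho^{5/4}),\qquad c_2=Y\phi(p).
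\]
By (F2), both $\imath^s_q(-y)$ and $\imath^u_p(x)$ lie within $O(h)$ of
$(x,0,0)$. Since $h^\theta\le\rho^{5/4}$,
\[
\phi(q)=\phi(\imath^u_p(x))+c_2y+O(\rho^{5/4}).
\]
Exchanging the roles of $X$ and $Y$ proves the first formula, with $B(y)$ the
value of $dz(X)$ at $\imath^s_p(y)$.

It remains to compute $\phi$ along the curve $x\mapsto\imath^u_p(x)$. By
\eqref{eq:slope},
\[
\phi/\varkappa=dz\big(e_3+a(p)e_2+b(p)e_1\big)
+(a-a(p))\,dz(e_2)+(b-b(p))\,dz(e_1).
\]
Along the curve the frame is bounded in $C^2$, and so $\varkappa,a,b$ are
bounded in $C^\theta$. The first term vanishes at $p$, so it is $cx+O(\rho^2)$
with $c=O(1)$. Also $dz(e_2)=\varkappa(p)^{-1}+O(\rho)$ and $dz(e_1)=O(\rho)$.
Thus
\[
\phi/\varkappa=cx+\varkappa(p)^{-1}(a_p(x)-a(p))+O(\rho^{1+\theta}).
\]
This is $O(\rho^\theta)$, and $\varkappa=\varkappa(p)+O(\rho^\theta)$. Hence
$\phi(\imath^u_p(x))=A(x)+O(\rho^{2\theta})$, with
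$A(x)=a_p(x)-a(p)+\varkappa(p)cx$.
\end{proof}

We now replace $X$ and $Y$ by the model fields
\[
X_0=\partial_x+(B(y)+c_1x)\,\partial_z,\qquad
Y_0=\partial_y+(A(x)+c_2y)\,\partial_z .
\]
The differences $X-X_0$ and $Y-Y_0$ have $z$-component $O(\rho^{5/4})$, but
their other components are only $O(\rho^\theta)$. We compensate by smoothing in
$x$ and $y$. Let $P_x$ and $P_y$ be the averages over translations by $[-h,h]$
in $x$ and in $y$. They are commuting self-adjoint contractions of $L^2$, they
commute with derivatives, and
\[
\|\varphi-P_x^2\varphi\|\le2h\|\partial_x\varphi\|,\qquad
\|\partial_xP_x\varphi\|\le h^{-1}\|\varphi\|,
\]
and likewise for $y$. The functions $u_1=P_xP_yu$ and $v_1=P_xP_yv$ are still
supported in a box at $p$.

Write $1-P_x^2P_y^2=(1-P_y^2)+(1-P_x^2)P_y^2$, and integrate by parts in $z$ in
the second term. By \eqref{eq:dxdy},
\begin{equation}\label{eq:smooth}
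\begin{aligned}
\delta\,|\langle\partial_zu,v\rangle-\langle\partial_zu_1,v_1\rangle|
&\le2\delta h\big(\|\partial_zu\|\|\partial_yv\|+\|\partial_xu\|\|\partial_zv\|\big)\\
&\lesssim h\rho^\theta\delta^{-1}=\rho^{3/20}.
\end{aligned}
\end{equation}
By (F2), $\|Xu_1-P_xP_yXu\|\lesssim h^\theta\|\nabla u\|$. With \eqref{eq:near}
and Lemma \ref{lem:box}, this gives
\begin{equation}\label{eq:modelnorm}
\|X_0u_1\|\lesssim\rho^{-1}+h^\theta\delta^{-1}+\rho^\theta h^{-1}
+\rho^{5/4}\delta^{-1}\lesssim\rho^{-1}.
\end{equation}
In the same way $\|Y_0v_1\|\lesssim\rho^{-1}$.

\subsection{Step III: Fourier transform in the third variable}

Choose an interval $I$ of length $\ell\asymp\rho$ such that $u_1$ and $v_1$ are
supported in $I^2\times\R$. Let a hat denote the Fourier transform in $z$, at a
fixed frequency $\eta\ne0$. Define functions on $I^2$ by
\[
U=e^{i\eta(xB(y)+c_1x^2/2)}\,\widehat{u_1},\qquad
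V=e^{i\eta(yA(x)+c_2y^2/2)}\,\widehat{v_1}.
\]
Then $|\partial_xU|=|\widehat{X_0u_1}|$, $|\partial_yV|=|\widehat{Y_0v_1}|$, and
\[
\widehat{u_1}\,\overline{\widehat{v_1}}
=e^{i\eta(yA(x)-xB(y))}\,e^{i\eta(c_2y^2-c_1x^2)/2}\,U\overline V .
\]
Substitute
\[
U(x,y)=\int_I1_{x'<x}\,\partial_xU(x',y)\,dx',\qquad
V(x,y)=\int_I1_{y'<y}\,\partial_yV(x,y')\,dy'.
\]
For fixed $(x',y')$, the resulting expression is the product of three factors:
the kernel of Proposition \ref{prop:model}, a function of $y$ bounded by
$|\partial_xU(x',y)|$, and a function of $x$ bounded by $|\partial_yV(x,y')|$.
We apply that proposition, and then the Cauchy--Schwarz inequality in $x'$ and
in $y'$. Since $\rho^{17/8}=\delta\rho^{-1/8}$, we obtain
\begin{equation}\label{eq:fiber}
\Big|\int_{I^2}\widehat{u_1}\,\overline{\widehat{v_1}}\,dx\,dy\Big|
\lesssim\rho^{\sigma/8}|\delta\eta|^{-\sigma}\cdot
\rho\|\widehat{X_0u_1}\|_{L^2(I^2)}\cdot\rho\|\widehat{Y_0v_1}\|_{L^2(I^2)} .
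\end{equation}

By Plancherel's theorem,
\[
\delta\,|\langle\partial_zu_1,v_1\rangle|\lesssim\int_\R|\delta\eta|\,
\Big|\int_{I^2}\widehat{u_1}\,\overline{\widehat{v_1}}\,dx\,dy\Big|\,d\eta .
\]
Put $R=\rho^{-\sigma/16}$. By \eqref{eq:fiber}, \eqref{eq:modelnorm} and the
Cauchy--Schwarz inequality in $\eta$, the frequencies with $|\delta\eta|\le R$
contribute $O(R\rho^{\sigma/8})$. The others satisfy
$|\delta\eta|\le R^{-1}|\delta\eta|^2$, so they contribute
$O(R^{-1}\delta^2\|\partial_zu_1\|\|\partial_zv_1\|)=O(R^{-1})$. Both
contributions are $O(\rho^{\sigma/16})$. Together with \eqref{eq:smooth}, this
proves \eqref{eq:goal} and Proposition \ref{prop:onescale}.\qed

\appendix

\section{Proof of Proposition \ref{prop:generic}}\label{app}

Let $g\in\fU(M)$ have generator $W$. Let $\alpha$ be the continuous invariant
$1$-form with kernel $E^u\oplus E^s$ and $\alpha(W)=1$.

\smallskip\noindent\emph{The open condition.}
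Let $p$ be fixed by $G=g^T$, where $T>0$, and assume $\det DG_p=1$. Let
$\xi_u\in E^u(p)$ and $\xi_s\in E^s(p)$ be non-zero. They are eigenvectors of
$DG_p$ with eigenvalues $\Lambda$ and $\Lambda^{-1}$ for some $\Lambda$. In a
chart at $p$ put
\[
\Theta=\alpha_p\big(D^2G_p(\xi_u,\xi_s)\big).
\]
This is the periodic obstruction of Foulon and Hasselblatt \cite{FH}. Let
$\fU_0$ be the set of flows for which $\Theta\ne0$ for some such choice. A
hyperbolic closed orbit persists, and its period and eigenvectors vary
continuously, so $\fU_0$ is $C^3$-open.

Every $g\in\fU_0$ is rough. Indeed, parametrize $W^u(p)$ by a curve $\gamma$
with $\gamma(0)=p$ and $\gamma'(0)=\xi_u$, and suppose that
$t\mapsto\alpha_{\gamma(t)}$ has a derivative $\dot\alpha$ at $0$.
Differentiating the identity
$\alpha_{G\gamma(t)}(DG_{\gamma(t)}\xi_s)=\alpha_{\gamma(t)}(\xi_s)$ at $t=0$
gives
\[
\Lambda\,\dot\alpha(\Lambda^{-1}\xi_s)+\Theta=\dot\alpha(\xi_s),
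\]
and so $\Theta=0$.

\smallskip\noindent\emph{Density.}
Given $g\in\fU(M)$, take a point $p$ of least period $T$ with
$\det Dg^T_p=1$. If $M$ is orientable, any periodic point will do. In general,
if a closed orbit reverses orientation, shadow a homoclinic excursion from it
followed by $n$ turns around it. For large $n$ this gives primitive closed
orbits, which preserve and reverse orientation alternately as $n$ increases.

Take a flow box centered at $p$ that meets the orbit only along the $z$-axis,
with $W=\partial_z$, $\Leb=dx\,dy\,dz$, $\partial_x\in E^u(p)$ and
$\partial_y\in E^s(p)$. We use $\xi_u=\partial_x$ and $\xi_s=\partial_y$. Let
$H=\frac12x^2y\,\chi(x,y)\,\zeta(z)$ be smooth and compactly supported in the
box, where $\chi=1$ near $0$, and $\zeta$ is supported in $\{z>0\}$ and has
integral $1$. The field
\[
W_\eps=W+\eps\,(\partial_xH\,\partial_z-\partial_zH\,\partial_x)
\]
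is divergence-free, tends to $W$ in $C^\infty$ as $\eps\to0$, and is Anosov for
small $\eps$. Near the $z$-axis it equals
$(1+\eps xy\zeta(z))\partial_z+O(|(x,y)|^3)$. So near $p$ its time-$T$ map is
$G\circ\Psi$, with
\[
\Psi(x,y,z)=(x,y,z+\eps xy)+O(|(x,y)|^3).
\]
The derivative at $p$ and the generator at $p$ are unchanged, and hence so are
$\xi_u$, $\xi_s$ and $\alpha_p$. The number $\Theta$ becomes $\Theta+\eps$. So
$W_\eps$ generates a flow in $\fU_0$ for all small $\eps\ne0$.

\smallskip\noindent\emph{Mixing.}
Anosov's alternative \cite[Theorem 14]{An} says that a flow $g\in\fU(M)$ that
is not mixing is a suspension with constant return time $T$. In that case there
is a continuous map $\pi:M\to\R/T\Z$ with $\pi\circ g^t=\pi+t$. By uniform
continuity, $\pi$ is constant on strong stable and strong unstable leaves. So
it is uniformly $C^\infty$ along the weak stable and the strong unstable
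foliations. Journ\'e's lemma \cite{Jou} says that a function that is uniformly
$C^\infty$ along two transverse continuous foliations with uniformly smooth
leaves is $C^\infty$. Thus $E^u\oplus E^s=\ker d\pi$ is smooth, and $g$ is not
rough.\qed

\end{document}
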